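\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\begin{document}

\title{On the least perimeter of arbitrarily many bubbles in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the least perimeter needed to enclose and separate $k$ prescribed volumes in $\R^n$, up to a factor $1+O(n^{-1/5})$ which is uniform in the number of bubbles and in their volumes. The answer is explicit and has a phase transition: up to $2^{n/2}$ bubbles gain asymptotically nothing by sharing walls, whereas $(2+\delta)^{n/2}$ equal bubbles save a definite fraction of their area. No choice of volumes brings the perimeter below $1/\sqrt2-o(1)$ times that of separate balls. The main difficulty is the interaction of bubbles of very different sizes, which we handle by dissolving the bubbles one at a time along the heat flow.
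\end{abstract}

\section{Introduction}

Let $V$ denote Lebesgue measure on $\R^n$, $n\ge2$, and let $A(U)=\H^{n-1}(\partial^*U)$ denote the perimeter of a Borel set $U$ \cite{Maggi}. By a $k$-cluster $\Omega$ we mean disjoint Borel sets $\Omega_1,\ldots,\Omega_k$ of finite volume and perimeter, called bubbles, together with the exterior cell $\Omega_0=\R^n\setminus\cup_{i=1}^k\Omega_i$. Bubbles may be disconnected. The total perimeter, which counts each wall once, and the multi-bubble isoperimetric profile are
\[
A(\Omega):=\frac12\sum_{i=0}^kA(\Omega_i)~,~~ \I_n(v):=\inf\{A(\Omega): V(\Omega_i)=v_i,\ i=1,\ldots,k\},
\]
where $v\in(0,\infty)^k$. By a theorem of Almgren \cite{Almgren} (see \cite[Theorem 29.1]{Maggi}), the infimum is attained by a cluster with bounded bubbles.

Write $\beta_n$ for the perimeter of a ball of unit volume. Applying the isoperimetric inequality to each bubble, and comparing with disjoint balls, gives
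\begin{equation}\label{eq:trivial}
\frac12\,\beta_n\sum_{i=1}^kv_i^{\frac{n-1}n}\le\I_n(v)\le\beta_n\sum_{i=1}^kv_i^{\frac{n-1}n}.
\end{equation}
We locate $\I_n(v)$ within this interval. Define the non-decreasing function $\theta:[0,1]\to[1/\sqrt2,1]$ by
\[
\theta(x):=\begin{cases}\dfrac{x+\sqrt{1-x^2}}{\sqrt2}&0\le x\le1/\sqrt2,\\[2mm] 1&1/\sqrt2\le x\le1,\end{cases}
\]
and set
\[
\F_n(v):=\beta_n\sum_{i=1}^kv_i^{\frac{n-1}n}\,\theta\bigg(\Big(\frac{v_i}{v_1+\ldots+v_k}\Big)^{1/n}\bigg).
\]

\begin{thm}\label{thm:main}
There is a universal constant $C$ so that for all $n\ge2$, \textbf{all} $k\ge1$ and \textbf{all} $v\in(0,\infty)^k$,
\[
(1-Cn^{-1/5})\,\F_n(v)\le\I_n(v)\le(1+Cn^{-1/5})\,\F_n(v).
\]
\end{thm}

\begin{rem}
Thus each bubble pays the perimeter of a ball of its own volume, times a discount which depends only on the ratio of two radii: that of this ball, and that of a ball holding the total volume. The sizes of the other bubbles matter only through their sum. We do not claim that the exponent $1/5$ is optimal.
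\end{rem}

\begin{corollary}\label{cor:threshold}
Let $R_n(v):=\I_n(v)/(\beta_n\sum_iv_i^{(n-1)/n})$.
\begin{enumerate}
\item If $k\le2^{n/2}$, then $R_n(v)=1-O(n^{-1/5})$ for all $v\in(0,\infty)^k$.
\item For $k$ equal volumes, $R_n(v)=\theta(k^{-1/n})+O(n^{-1/5})$. In particular, $2^{n/2}$ above cannot be replaced by $(2+\delta)^{n/2}$ for any fixed $\delta>0$.
\item The infimum of $R_n(v)$ over all $k$ and all $v$ is $1/\sqrt2+O(n^{-1/5})$.
\end{enumerate}
\end{corollary}

Milman and Neeman \cite{MN-connected} showed that a minimizing cluster has connected boundary, on $\R^n$ and on a large class of homogeneous manifolds. Their proof passes to the cluster of connected components, whose number and volumes are not known in advance. Being uniform, Theorem \ref{thm:main} applies to that cluster too, and shows that on average the bubbles of a minimizer do not shatter:

\begin{corollary}\label{cor:components}
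Let $\Omega$ be a minimizing cluster in $\R^n$ with open cells and volumes $v$, and let $\delta\in(0,1)$. Let $f_i$ be the fraction of the volume of $\Omega_i$ lying in connected components of volume at most $(1-\delta)^nv_i$. Then
\[
\sum_if_i\,v_i^{\frac{n-1}n}\le\frac{C}{\delta n^{1/5}}\sum_iv_i^{\frac{n-1}n}.
\]
\end{corollary}

\begin{rem}
This is much weaker than Heppes' conjecture that every bubble of a minimizer is connected \cite[Problem 5]{SM}, which we do not settle. Nor do we identify exact minimizers.
\end{rem}

The profile is known exactly when $k\le n+1$. After the double-bubble theorem \cite{HMRR,Reichardt} and the work of Milman and Neeman on $k\le\min(5,n)$ \cite{MN-structure,MN-quintuple}, Sullivan's conjecture on the optimality of standard bubbles was recently proved in that entire range by Wang \cite{Wang-noncritical,Wang}; see also \cite{Critical1,Critical2} for $k=n+1$. For larger $k$ there is no standard bubble, and the sharp results we know of, such as \cite{PT} and Hales' honeycomb theorem \cite{Hales}, are planar. In high dimension, the closest result to ours is due to Novaga and Song \cite{NS}. They proved that the least surface area of a convex lattice tile is $\sqrt2+o(1)$ times that of a ball of the same volume. As each wall of a tiling is shared by two tiles, their constant is $2\theta(0)$, corresponding to infinitely many congruent cells and no exterior. To the best of our knowledge, the function $\theta$, the threshold $2^{n/2}$, and the treatment of unequal volumes are new.

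\subsection{Ingredients of proof}

Let $P_tf(x)=\E f(x+\sqrt tG)$, with $G$ a standard Gaussian vector in $\R^n$. As in \cite{NS}, our starting point is to apply the Gaussian multi-bubble theorem of Milman and Neeman \cite{MN-Gaussian} around every point of space, at scale $\sqrt t$. However, one value of $t$ is efficient only for bubbles of comparable radii. The bounds obtained from different values of $t$ cannot be added, since small bubbles may sit on the walls of larger ones, and this may recur over arbitrarily many scales.

We therefore follow one quantity through all scales, allowing an additional phase which we call liquid. A \emph{wet partition} is a Borel partition $\Omega=(\Omega_0,\ldots,\Omega_k,\Omega_*)$ of $\R^n$ in which all cells but $\Omega_0$ are bounded, and the bubbles $\Omega_1,\ldots,\Omega_k$ have positive volume. The liquid $\Omega_*$ may be empty. Let $g_0,\ldots,g_k$ be independent standard Gaussian variables and let $g_*:=0$. For a probability vector $p=(p_0,\ldots,p_k,p_*)$, set
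\begin{equation}\label{eq:H}
H(p):=\inf_\kappa\Big\{\E\max_j(g_j-\kappa_j)+\sum_j\kappa_jp_j\Big\},
\end{equation}
and define
\[
\En_t(\Omega):=\frac1{\sqrt{2t}}\int_{\R^n}H\big((P_t\one_{\Omega_j}(x))_j\big)\,dx .
\]
For a cluster without liquid, $\En_t(\Omega)\le A(\Omega)$. For any wet partition, $\En_t$ is non-increasing in $t$; this follows from a Gaussian version of Wang's moment inequality \cite{Wang}. The principal new step is that a bubble may be dissolved at its own scale, releasing the correct amount of energy whatever its surroundings are. Throughout this work,
\[
\eps:=n^{-1/5},
\]
and $C$ and $n_0$ denote universal constants whose values may change from line to line.

\begin{thm}[Dissolving a bubble]\label{thm:dissolve}
Let $n\ge n_0$, let $\Omega$ be a wet partition with $k\geq 1$ bubbles, and set $v=V(\Omega_k)$ and $t=\eps v^{2/n}/(2\pi e)$. Then $\Omega_k$ can be distributed among the other cells so that the resulting wet partition $\Omega'$, with $k-1$ bubbles, satisfies
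\[
\En_t(\Omega)\ge\En_t(\Omega')+\frac{1-C\eps}{\sqrt2}\,\beta_nv^{\frac{n-1}n}.
\]
\end{thm}

The error is relative to the \textbf{dissolved bubble alone}, so the theorem may be applied any number of times. We dissolve bubbles in increasing order of size until all remaining radii are within a factor $\eps$ of the radius corresponding to the total volume. A single scale then suffices, and the interaction with the exterior produces $\theta$. The matching upper bound is given by a random power diagram, truncated by a suitable threshold.

\smallskip

Section \ref{sec:prelim} collects the facts we need about $H$ and the heat flow. Theorem \ref{thm:dissolve} is proved in Section \ref{sec:dissolve}, and the two halves of Theorem \ref{thm:main} in Sections \ref{sec:lower} and \ref{sec:upper}. Section \ref{sec:cor} contains the corollaries and an explicit lower bound for Kelvin's problem in $\R^3$.

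\section{Gaussian preliminaries}\label{sec:prelim}

Let $\gamma$ be the standard Gaussian measure, and let $\varphi$ and $\Phi$ be its one-dimensional density and distribution function. Set $z(p):=\sqrt{2\log(1/p)}$, and note that $z(pp')\le z(p)+z(p')$ and $z(1/2)\le2$. We will repeatedly use
\begin{equation}\label{eq:tail}
\Phi(-u)\ge e^{-(u_++2)^2/2}~~(u\in\R),\qquad \Phi(-u)\le e^{-u^2/2}~~(u\ge0).
\end{equation}
We refer to \cite{BGL} for Gaussian concentration, the Gaussian Poincar\'e inequality, hypercontractivity and the Euclidean log-Sobolev inequality.

\subsection{The assignment problem}

Let $Y=(Y_1,\ldots,Y_q)$ be a centered Gaussian vector and $p$ a probability vector. Define
\[
h:=\inf_{\kappa\in\R^q}\Big\{\E\max_i(Y_i-\kappa_i)+\langle\kappa,p\rangle\Big\}.
\]
Subtracting from $Y$ the average of its coordinates does not change $h$, so we may assume that $Y$ takes values in $E:=\{y:\sum_iy_i=0\}$. We write $h=h(p,\Gamma)$, where $\Gamma$ is the covariance of $Y$ on $E$. This function is continuous in $\Gamma\ge0$, and labels with $p_i=0$ may be omitted. By definition,
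\begin{equation}\label{eq:weak}
\E Y_I\le h(p,\Gamma)\quad\text{for every random label $I$ with law $p$,}
\end{equation}
however $I$ is coupled with $Y$. In particular, $0\le h\le\E\max_iY_i$.

Suppose now that $q\ge2$, $\Gamma>0$ and all $p_i>0$. Write $Y_i=\langle c_i,g\rangle$ with $g$ standard Gaussian in $\R^{q-1}$, so that $\Gamma=cc^T$ for the matrix $c$ with rows $c_i$. Abbreviate $c_{ij}=c_i-c_j$. The function being minimized is smooth, convex and coercive modulo constants. Its minimizer $\kappa$ is characterized by $\gamma(K_i)=p_i$, where
\[
K_i:=\{g:\langle c_i,g\rangle-\kappa_i\ge\langle c_j,g\rangle-\kappa_j\ \ \forall j\}.
\]
We call $\kappa_i$ the \emph{optimal offsets} and $Y_i-\kappa_i$ the \emph{scores}; thus label $i$ has the highest score with probability $p_i$. Each $K_i$ is a translated simplicial cone. Let $\sigma_{ij}$ be the Gaussian-weighted surface measure on the facet $K_i\cap K_j$, divided by $|c_{ij}|$, let $\ell_{ij}>0$ be its mass, and set
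\[
L:=\sum_{i<j}\ell_{ij}(e_i-e_j)(e_i-e_j)^T,
\]
a positive-definite operator on $E$. The derivative of $(\gamma(K_i))_i$ in $\kappa$ is $-L$. Hence $h$ is smooth, $\nabla_ph=\kappa$, and $\nabla_p^2h=-L^{-1}$ on $E$. By the divergence theorem $\int_{K_i}g\,d\gamma=\sum_j\ell_{ij}c_{ij}$, and therefore
\begin{equation}\label{eq:first}
h=\sum_{i<j}\ell_{ij}|c_{ij}|^2=\tr(L\Gamma)~,~~\nabla_\Gamma h=\tfrac12L .
\end{equation}

The next proposition and its proof are adapted from Wang's argument on the sphere \cite[Section 3]{Wang}.

\begin{prop}\label{prop:moment}
Let $p,\Gamma,L$ be as above. Let $(U_1,\ldots,U_q)$ be a Borel partition of $\R^n$ with $\gamma(U_i)=p_i$, and let $M$ be the matrix with rows $\int_{U_i}x\,d\gamma$. Then
\[
\tr(M^TL^{-1}M)\le h(p,\Gamma).
\]
\end{prop}

\begin{proof}
We first show that $h(p,\cdot)$ is concave. Vary $c$ along $c+sb$, where $b$ belongs to the $(q-1)^2$-dimensional space of $q\times(q-1)$ matrices with columns in $E$. Let $\dot\Gamma=bc^T+cb^T$, let $\dot\kappa$ be the derivative of the optimal offsets, and put $\phi_{ij}(g)=\langle b_{ij},g\rangle-\dot\kappa_{ij}$. The facet $K_i\cap K_j$ moves with normal speed $\phi_{ij}/|c_{ij}|$. As the masses are fixed, the antisymmetric fluxes $\int\phi_{ij}\,d\sigma_{ij}$ sum to zero over $j$ for each $i$. Differentiating $\frac{d}{ds}h=\sum_i\int_{K_i}\langle b_i,g\rangle d\gamma$, and using this fact and (\ref{eq:first}), we obtain
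\[
\nabla^2_\Gamma h(\dot\Gamma,\dot\Gamma)+\tr(b^TLb)=\frac{d^2}{ds^2}h=\sum_{i<j}\int\phi_{ij}^2\,d\sigma_{ij}.
\]
The fluxes depend linearly on $b$ and lie in a space of dimension $\binom q2-(q-1)$. Hence they all vanish on a subspace $\mathcal N$ of dimension at least $\binom q2$. For $b\in\mathcal N$,
\[
\nabla^2_\Gamma h(\dot\Gamma,\dot\Gamma)=\sum_{i<j}\ell_{ij}\Big(\Var_{\sigma_{ij}/\ell_{ij}}\langle b_{ij},g\rangle-|b_{ij}|^2\Big).
\]
Now, a standard Gaussian vector conditioned on a closed convex set containing no line has variance strictly less than $1$ in every unit direction $u$. Indeed, its marginal has density proportional to $\varphi w$, where the Gaussian measure $w$ of the sections is log-concave. The variance is thus at most $1$ \cite{BL}, with equality only if $\log w$ is affine on $\R$. In that case the bounded function $w$ is constant, so all sections meet a fixed ball of $u^\perp$, and the set contains a line.

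Applying this within the hyperplane of each facet, we see that $\nabla_\Gamma^2h(\dot\Gamma,\dot\Gamma)<0$ for $0\ne b\in\mathcal N$. In particular $b\mapsto\dot\Gamma$ is injective on $\mathcal N$, so it maps $\mathcal N$ onto the $\binom q2$-dimensional space of symmetric operators on $E$. This proves concavity, which extends to $\Gamma\ge0$ by continuity.

Finally, let $c'=L^{-1}M$. By (\ref{eq:weak}), concavity and (\ref{eq:first}),
\[
\tr(M^TL^{-1}M)\le h(p,c'c'^T)\le h+\tfrac12\tr\big(L(c'c'^T-\Gamma)\big)=\tfrac12h+\tfrac12\tr(M^TL^{-1}M).\qedhere
\]
\end{proof}

\subsection{Heat flow}

The function $H$ of (\ref{eq:H}) corresponds to the affinely independent points $e_0,\ldots,e_k,0$, so all of the above applies to it. When $p_*=0$ we omit the label $*$, or equivalently set $\kappa_*=+\infty$ and $\kappa_*p_*=0$.

\begin{prop}\label{prop:monotone}
For every wet partition $\Omega$, $t\mapsto\En_t(\Omega)$ is non-increasing. If $\Omega_*=\emptyset$ and $\Omega$ is a cluster, then $\En_t(\Omega)\le A(\Omega)$ for all $t>0$.
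\end{prop}

\begin{proof}
Omit the liquid if it is null, so that $p=(P_t\one_{\Omega_j}(x))_j$ has positive entries; if only the exterior remains then $\En_t=0$. The partition $(\Omega-x)/\sqrt t$ has Gaussian masses $p$ and moment matrix $\sqrt t\,\nabla p$. By Proposition \ref{prop:moment},
\[
\big(\partial_t-\tfrac12\Delta\big)H(p)=\tfrac12\tr(\nabla p^TL^{-1}\nabla p)\le\frac{H(p)}{2t}.
\]
Thus $u_t=H(p)/\sqrt{2t}$ is a subsolution of the heat equation, bounded for $t\ge s>0$. The maximum principle gives $u_t\le P_{t-s}u_s$, and integrating yields the first assertion.

The Gaussian multi-bubble theorem \cite[Theorem 1.1]{MN-Gaussian} states that among partitions of $\R^N$ into $q\le N+1$ cells of given positive Gaussian measures, the Gaussian-weighted total perimeter is minimized by the Voronoi cells of $q$ equidistant points. By (\ref{eq:first}) with $|c_{ij}|=\sqrt2$, the minimal value is $H(p)/\sqrt2$. Taking products with a Euclidean factor, this remains a lower bound for every $q$. Applied to $(\Omega-x)/\sqrt t$, it reads
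\[
\frac{H(p)}{\sqrt2}\le\sqrt t\int_{\cup_i\partial^*\Omega_i}(2\pi t)^{-n/2}e^{-|y-x|^2/(2t)}\,d\H^{n-1}(y).
\]
Integrating in $x$ gives the second assertion.
\end{proof}

The dimension enters the lower bound through the following estimate, obtained by the classical method of differentiating $L^r$ norms. We will combine it with the elementary bound $\beta_n\le\sqrt{2\pi en}$.

\begin{lemma}\label{lem:spread}
Let $U\subset\R^n$ be a bounded Borel set of volume $v>0$, let $p=P_t\one_U$, and let $X$ have density $p/v$. Set $T=n\log(1+2\pi e\,t\,v^{-2/n})$. Then
\[
\P\big(z(p(X))\le\sqrt T-u\big)\le e^{-u^2/2}\quad\forall u>0 .
\]
In particular, $\int p\,(\sqrt T-z(p))_+\,dx\le2v$.
\end{lemma}

\begin{proof}
Fix $r>1$, and define $D=D(t)\ge0$ by $\int p^r=ve^{-(r-1)D}$. Let $f^2=p^r/\int p^r$. Integration by parts gives $D'=\frac2r\int|\nabla f|^2$. Jensen's inequality applied to $\int f^2\log(p^{1-r})$ gives $\int f^2\log p\ge-D$, and hence $\int f^2\log f^2\ge-D-\log v$. The Euclidean log-Sobolev inequality
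\[
\int|\nabla f|^2\ge\frac{\pi en}2\exp\Big(\frac2n\int f^2\log f^2\Big)
\]
now yields $(e^{2D/n})'\ge2\pi ev^{-2/n}/r$. Therefore $D\ge\frac n2\log(1+2\pi etv^{-2/n}/r)\ge T/(2r)$. For $0<w<\sqrt T$, Markov's inequality for $p(X)^{r-1}$ gives
\[
\P\big(z(p(X))\le w\big)\le\exp\Big((r-1)\Big(\frac{w^2}2-\frac T{2r}\Big)\Big),
\]
and we choose $r=\sqrt T/w$.
\end{proof}

\section{Dissolving a bubble -- proof of Theorem \ref{thm:dissolve}}\label{sec:dissolve}

A point of $\Omega_k$ will be given to a cell which has non-negligible density nearby, if there is one, and to the liquid otherwise. The next lemma shows that either move releases about $z(p_k)$ per unit mass. We call a probability vector \emph{diffuse} if all of its entries are at most $1/(16n)$.

\begin{lemma}\label{lem:transfer}
Let $p=(p_0,\ldots,p_k,p_*)$ be a probability vector with $k\ge1$ and $p_0,\ldots,p_k>0$, and let $z_j=z(p_j)$. Define $w_j:=z_k-4z_j-6$ for $0\le j<k$, and
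\[
w_*:=\max\Big\{0,\ z_k-4z_*-6,\ \big((1-n^{-1/2})z_k-\sqrt{2\log(4n)}-4\big)\one_{\{p\text{ diffuse}\}}\Big\}.
\]
If $p'_j=p_j+m_j$ for $j\ne k$, where $m_j\ge0$ and $\sum_{j\ne k}m_j=p_k$, then
\[
H(p)\ge H(p')+\sum_{j\ne k}m_jw_j-p_k .
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be the optimal offsets for $p$, let $S_j=g_j-\kappa_j$, and let $S=\max_{0\le j<k}S_j$. Given $s\in[-\infty,\infty)$, put $\sigma=\max(-\kappa_*,-\kappa_k,s)$. By Jensen's inequality in $g_k$,
\[
\E\max(S,\sigma)\le\E\max(S,S_*,S_k)+\E(s-S)_+ .
\]
Test the infimum defining $H(p')$ with the offsets $\kappa_0,\ldots,\kappa_{k-1},-\sigma$. Since $-\sigma p_*\le\kappa_*p_*$, this gives
\begin{equation}\label{eq:transfer}
H(p)-H(p')\ge\sum_{0\le j<k}m_j(\kappa_k-\kappa_j)+m_*\max(\kappa_k-\kappa_*,0,\kappa_k+s)-\E(s-S)_+ .
\end{equation}

Fix $j\ne k$ with $p_j>0$, possibly $j=*$, and let $d=\kappa_k-\kappa_j$. As $p_j\le\P(g_j-g_k\ge-d)$, we have $d+\sqrt2z_j\ge0$. Consider the event that $g_j\le z_j+2$ and $j$ beats all labels other than $k$. It has probability at least $p_j/2$ and is independent of $g_k$. Hence $p_k\ge\frac{p_j}2\Phi(-d-z_j-2)$, and by (\ref{eq:tail}),
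\[
z_k\le z_j+4+(d+z_j+2)_+\le d+4z_j+6 .
\]
If $p$ is not diffuse, the lemma follows from (\ref{eq:transfer}) with $s=-\infty$.

Suppose that $p$ is diffuse. The point is that $S$ then has a very thin lower tail. Let $s_0$ be the median of $S$, and let $a_j=s_0+\kappa_j$. Since $\P(S<S_*)\le p_*+p_k<1/2$, we have $S_*<s_0$. It follows that $p_k\ge\Phi(-a_k)/2$, whence $a_k\ge0$ and $a_k\ge z_k-4$. Similarly, $p_j\ge\Phi(-a_j)/4$ for $0\le j<k$. In terms of $\psi:=-\log\Phi$, we thus have
\[
\psi(a_j)\le2\Phi(-a_j)\le\frac1{2n}~~(0\le j<k),\qquad\sum_{0\le j<k}\psi(a_j)=\log2 .
\]
Define $\bar a$ by $\psi(\bar a)=1/(2n)$. Then $0<\bar a\le\sqrt{2\log(4n)}$, and $a_j\ge\bar a$ for $j<k$.

The function $\psi$ is log-concave. Indeed, $(\Phi/\varphi)(a)=\int_0^\infty e^{ar-r^2/2}dr$ is log-convex, and $\psi(a)=\int_a^\infty\varphi/\Phi$ is the tail integral of its reciprocal. Hence $\psi(a-r)/\psi(a)$ is non-decreasing in $a$ for each $r\ge0$. Consequently, for $u\ge0$,
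\[
-\log\P(S\le s_0-\bar a-u)=\sum_{0\le j<k}\psi(a_j-\bar a-u)\ge\frac{\psi(-u)}{\psi(\bar a)}\log2\ge\frac{nu^2}2 .
\]
Choose $s=s_0-\bar a-z_k/\sqrt n$. Then
\[
\E(s-S)_+\le\int_{z_k/\sqrt n}^\infty e^{-nu^2/2}du\le p_k~,~~\kappa_k+s\ge(1-n^{-1/2})z_k-\bar a-4,
\]
and (\ref{eq:transfer}) concludes the proof.
\end{proof}

The best recipient in Lemma \ref{lem:transfer} depends on $p$, and hence on the center $x$ of the Gaussian. To obtain a partition, to which Proposition \ref{prop:monotone} applies again, the recipient must instead depend only on the point $y\in\Omega_k$ being reassigned. Concentration and hypercontractivity allow us to pass from one to the other.

\begin{proof}[Proof of Theorem \ref{thm:dissolve}]
Write $p_j=P_t\one_{\Omega_j}$ and $z_j=z(p_j)$. Call $y\in\Omega_k$ \emph{hosted} if $P_{2t}\one_{\Omega_j}(y)\ge n^{-9}$ for some $j\ne k$, possibly $j=*$, and let $J(y)$ be the first such label. If $y$ is not hosted, set $J(y)=*$. Let $\Omega'$ be obtained by moving each $y\in\Omega_k$ to the cell $J(y)$.

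Let $Y$ be uniformly distributed in $\Omega_k$ and let $X=Y+\sqrt tG$, so that $X$ has density $p_k/v$. Apply Lemma \ref{lem:transfer} at each $x$ with $m_j=P_t\one_{\{J=j\}}(x)$, and integrate:
\begin{equation}\label{eq:gain}
\En_t(\Omega)\ge\En_t(\Omega')+\frac v{\sqrt{2t}}\big(\E\,w_{J(Y)}(X)-1\big).
\end{equation}
We estimate the expectation by conditioning on $Y=y$.

Suppose that $y$ is hosted, and let $j=J(y)$. Every Borel set $U$ satisfies $|\int_Ux\,d\gamma|\le\gamma(U)z(\gamma(U))$, by Jensen's inequality for exponentials of linear functions. Hence $\sqrt t|\nabla p_j|\le p_jz_j$, which says that $z_j(y+\sqrt tG)$ is a $1$-Lipschitz function of $G$. Since $\E\,p_j(y+\sqrt tG)\ge n^{-9}$, this function is at most $z(n^{-9}/2)$ with probability at least $n^{-9}/2$. Gaussian concentration gives
\[
\E\big(z_j(X)\mid Y=y\big)\le2z(n^{-9}/2)\le C\sqrt{\log n}.
\]

Suppose that $y$ is not hosted. The function $G\mapsto p_j(y+\sqrt tG)$ is the image of the indicator of $(\Omega_j-y)/\sqrt{2t}$ under the Ornstein--Uhlenbeck operator with correlation $1/\sqrt2$. This operator is a contraction from $L^{3/2}(\gamma)$ to $L^2(\gamma)$, and so
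\[
\E\Big(\sum_{j\ne k}p_j(X)^2\Bigm|Y=y\Big)\le\sum_{j\ne k}\big(P_{2t}\one_{\Omega_j}(y)\big)^{4/3}\le n^{-3}.
\]
Thus $\max_{j\ne k}p_j(X)>1/(16n)$ with conditional probability at most $256/n$.

Finally, apply Lemma \ref{lem:spread} to $\Omega_k$. Here $T=n\log(1+\eps)$ is of order $n^{4/5}$, so $\P(p_k(X)>1/(16n))\le1/n$ for $n\ge n_0$. Hence the event that $Y$ is not hosted and $p(X)$ is not diffuse has probability at most $C/n$. On this event we use $w_*\ge0$. Combining the cases,
\[
\E\,w_{J(Y)}(X)-1\ge(1-n^{-1/2})\,\E\min(z_k(X),\sqrt T)-\frac{C\sqrt T}n-C\sqrt{\log n}\ge(1-C\eps)\sqrt T,
\]
where the last step uses Lemma \ref{lem:spread} again. Since $T/t\ge(1-\eps)2\pi en\,v^{-2/n}\ge(1-\eps)\beta_n^2v^{-2/n}$, the assertion follows from (\ref{eq:gain}).
\end{proof}

\section{The exterior cell -- proof of the lower bound}\label{sec:lower}

For $z,w\ge0$ define
\[
\Theta(z,w):=\max_{0\le a\le\min(z,w)}\big(a+\sqrt{z^2-a^2}\big).
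\]
This equals $w+\sqrt{z^2-w^2}$ if $w\le z/\sqrt2$, and $\sqrt2z$ otherwise. Thus $\Theta$ is $1$-homogeneous, it is non-decreasing and $\sqrt2$-Lipschitz in each variable, and $\Theta(1,x)=\sqrt2\,\theta(x)$.

\begin{lemma}\label{lem:exterior}
Let $p$ be as in Lemma \ref{lem:transfer}, and set $\bar p=1-p_0$ and $\bar z=z(\bar p)$. Then
\[
H(p)\ge\sum_{i=1}^kp_i\,\Theta(z_i,\bar z)-C\bar p .
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be the optimal offsets and $S_j=g_j-\kappa_j$. We are free to add a constant to $\kappa$.

Suppose first that $\bar z\le4$. Normalize $\kappa$ so that $0$ is a median of $\max_jS_j$. This maximum has variance at most $1$, so its mean is at least $-1$. Since $\P(S_j>0)\le1/2$, all $\kappa_j\ge0$. For $1\le i\le k$ we have $p_i\ge\Phi(-\kappa_i)/2$, and so $\kappa_i\ge z_i-4$. Hence $H(p)\ge\sum_{i=1}^kp_iz_i-5$. This suffices, since $\Theta(z_i,\bar z)\le z_i+4$ and $\bar p\ge e^{-8}$.

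Suppose now that $\bar z>4$, and normalize $\kappa_0=0$. Then $\E\max_jS_j\ge\E g_0=0$, so $H(p)\ge\sum_{j\ne0}\kappa_jp_j$. Let $0\le a\le\bar z-4$. By (\ref{eq:tail}), $\Phi(-a)\ge2\bar p$. On the other hand, $\bar p\ge\Phi(-a)\,\P(\max_{j\ne0}S_j>-a)$, and therefore
\[
\P\big(\max_{j\ne0}S_j\le-a\big)\ge\tfrac12 .
\]
In particular $\kappa_j\ge a\geq 0$ for all $j\ne0$, including $j=*$. A label $1\le i\le k$ wins whenever its score is the only one exceeding $-a$, so $p_i\ge\frac12\Phi(-a)\Phi(a-\kappa_i)$. By (\ref{eq:tail}) and the triangle inequality,
\[
z_i\le\sqrt{2\log2+(a+2)^2+(\kappa_i-a+2)^2}\le\sqrt{a^2+(\kappa_i-a)^2}+4 .
\]
As $z_i\ge\bar z$, optimizing over $a$ gives $\kappa_i\ge\Theta(z_i-4,\bar z-4)\ge\Theta(z_i,\bar z)-12$.
\end{proof}

\begin{prop}\label{prop:top}
Let $n\ge n_0$, and let $\Omega$ be a wet partition with $V(\R^n\setminus\Omega_0)\le1$, whose bubbles have volumes $u_i\ge\eps^n$. Then for $\bar t=\eps^3/(2\pi e)$,
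\[
\En_{\bar t}(\Omega)\ge(1-\eps)\beta_n\sum_iu_i^{\frac{n-1}n}\theta(u_i^{1/n})-C\eps\beta_n .
\]
\end{prop}

\begin{proof}
We may assume that there is at least one bubble. Let $x_i=u_i^{1/n}\in[\eps,1]$. Let $T_i$ and $\bar T$ be the parameters in Lemma \ref{lem:spread} for $\Omega_i$ and $\R^n\setminus\Omega_0$ at time $\bar t$. Since $\eps^3/x_i^2\le\eps$,
\[
T_i\ge(1-\eps)n\eps^3/x_i^2~,~~\bar T\ge(1-\eps)n\eps^3 .
\]
At every point of $\R^n$ we have
\[
\Theta(z_i,\bar z)\ge\Theta\big(\sqrt{T_i},\sqrt{\bar T}\big)-\sqrt2\big(\sqrt{T_i}-z_i\big)_+-\sqrt2\big(\sqrt{\bar T}-\bar z\big)_+ .
\]
Multiply by $p_i$, sum and integrate. Since $\sum_{i\geq 1} p_i\le\bar p$, Lemma \ref{lem:spread} bounds the total contribution of the last two terms by a constant. Lemma \ref{lem:exterior} then gives
\[
\sqrt{2\bar t}\;\En_{\bar t}(\Omega)\ge(1-\eps)\sqrt{2n\eps^3}\sum_iu_i\frac{\theta(x_i)}{x_i}-C .
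\]
It remains to note that $n\eps^3/\bar t=2\pi en\ge\beta_n^2$ and $1/\sqrt{\bar t}=\eps\sqrt{2\pi en}\le C\eps\beta_n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Increasing $C$, we may assume that $n\ge n_0$, and by scaling that $\sum_iv_i=1$. Then $\F_n(v)\ge\beta_n/\sqrt2$. Start from a minimizing cluster $\Omega$, viewed as a wet partition with no liquid.

As long as some bubble has volume less than $\eps^n$, choose a bubble whose current volume $u$ is smallest, and dissolve it by Theorem \ref{thm:dissolve} at time $\eps u^{2/n}/(2\pi e)$. The remaining bubbles can only grow, so the successive times are non-decreasing, and they are all less than $\bar t$. The exterior can only grow as well, so Proposition \ref{prop:top} applies to the final partition.

Let $u_i\ge v_i$ be the volume of the $i$-th bubble when it is dissolved, or at the end if it survives. Using Proposition \ref{prop:monotone} at the start and between consecutive times, we obtain
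\[
A(\Omega)\ge(1-C\eps)\beta_n\bigg(\sum_{i\text{ dissolved}}\frac{u_i^{\frac{n-1}n}}{\sqrt2}+\sum_{i\text{ surviving}}u_i^{\frac{n-1}n}\theta(u_i^{1/n})\bigg)-C\eps\beta_n .
\]
Each term is non-decreasing in $u_i$, so we may replace $u_i$ by $v_i$. For a dissolved bubble, $\theta(v_i^{1/n})\le\theta(\eps)\le(1+\eps)/\sqrt2$. Therefore $A(\Omega)\ge(1-C\eps)\F_n(v)$.
\end{proof}

\section{Random clusters -- proof of the upper bound}\label{sec:upper}

Merging two bubbles, or discarding one into the exterior, never increases the total perimeter. Moreover, changing volumes by a factor polynomial in $n$ changes lengths by only $1+O(\log n/n)$. It is therefore enough to construct clusters satisfying upper bounds on their volumes.

\begin{prop}\label{prop:block}
Let $n\ge n_0$, $x\in(0,1]$ and $u>0$. There is a bounded cluster whose bubbles have volume at most $u$, whose total volume $W$ satisfies $0<W\le u/x^n$, and whose total perimeter is at most $(1+C\eps)\beta_nu^{-1/n}\theta(x)W$.
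\end{prop}

The scores below are those of a standard max-stable random field (see \cite{KSH}). We add a threshold which confines the cluster.

\begin{proof}
If $x\ge1/\sqrt2-\eps$, take one ball of volume $u$. Otherwise set $b=\sqrt{1-x^2}/x$, and note that $1+\eps\le b\le1/x$. Let $\nu$ be the volume of a ball of radius $\sqrt n$. By scaling we may assume that $u=2(1+\eps)^nx^n\nu$, so that
\begin{equation}\label{eq:scale}
\sqrt n/x\le(1+C\eps)\beta_nu^{-1/n}.
\end{equation}

Let $\{(h_j,\xi_j)\}_{j\ge1}$ be a Poisson process on $\R\times\R^n$ with intensity $e^{-h}dh\,d\gamma(\xi)$, and define
\[
S_j(y)=h_j+b\langle\xi_j,y\rangle-\frac{b^2|y|^2}2~,~~S_0(y)=bn\log\frac{|y|}{\sqrt n}~,~~\Lambda=e^{-S_0}.
\]
For $j\geq 1$, let $D_j$ be the set where $S_j$ exceeds all other scores, including $S_0$. Almost surely only finitely many $D_j$ meet any given ball, since for every $K$ only finitely many points satisfy $h_j+K|\xi_j|>-K$. For fixed $y$, the points $(S_j(y),\xi_j-by)$ again form a Poisson process with intensity $e^{-s}ds\,d\gamma$, and $\nabla S_j(y)=b(\xi_j-by)$.

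In particular, $y\in\cup_jD_j$ with probability $1-e^{-\Lambda(y)}$. In the variable $r=(|y|/\sqrt n)^n$ we have $dy=\nu\,dr$ and $\Lambda=r^{-b}$. Hence, in terms of Euler's Gamma function,
\[
\int(1-e^{-\Lambda})\,dy=\nu\,\Gamma(1-1/b)=:W_0\ge\nu~,~~\int\Lambda e^{-\Lambda}dy=\frac{W_0}b .
\]

We compute expected areas by the Mecke formula \cite[Chapter 4]{LP}, integrating over one of the heights $h_j$ by the coarea formula. Let $G,G'$ be independent standard Gaussian vectors. The set where two scores $S_i,S_j$ with $i,j\ge1$ tie for the maximum has expected $\H^{n-1}$-measure
\[
\frac{\E|bG-bG'|}2\int\!\!\int_{S_0(y)}^\infty e^{-2s}e^{-e^{-s}}ds\,dy\le b\sqrt{\frac n2}\int(1-e^{-\Lambda}-\Lambda e^{-\Lambda})\,dy=\sqrt{\frac n2}\,(b-1)W_0 .
\]
The set where some $S_j$ ties with $S_0$ for the maximum has expected measure
\[
\int\Lambda e^{-\Lambda}\,\E|bG-\nabla S_0|\,dy\le b\sqrt n\int\Lambda e^{-\Lambda}\sqrt{1+\Lambda^{2/(bn)}}\,dy\le\sqrt{2n}\,W_0 .
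\]
The last step is Jensen's inequality, as $\Lambda$ has mean $1-1/b$ under the normalized measure $\Lambda e^{-\Lambda}dy$. The two bounds add up to
\begin{equation}\label{eq:area}
\sqrt{\frac n2}\,(b+1)W_0=\frac{\sqrt n}x\,\theta(x)W_0 .
\end{equation}

Now intersect all $D_j$ with the centered ball $B$ of radius $(1+\eps/2)\sqrt n$. Its volume is $\nu r_0\le u/x^n$, where $r_0=(1+\eps/2)^n$. In expectation, this loses volume at most $\nu r_0^{1-b}/(b-1)$ and adds area at most $\sqrt n\,\nu r_0^{1-b}$. Since $r_0^{1-b}\le e^{-\eps^2n/3}$, these are at most $\eps W_0$ and $\eps\sqrt nW_0$ for $n\ge n_0$.

Next, let $B_j$ be the ball of radius $(1+\eps)x\sqrt n$, and hence volume $u/2$, centered at $y_j=bx^2\xi_j$. Fix $y\in B$. Conditionally on $y$ being covered, the winning index $j$ has $G=\xi_j-by$ standard Gaussian, and $y-y_j=x^2(y-bG)$. We have
\[
\E|y-bG|\le\sqrt{|y|^2+b^2n}\le(1+\eps/2)\sqrt n/x ,
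\]
so by Gaussian concentration $y\notin B_j$ with probability at most $e^{-\eps^2n/8}\le\eps$. Thus $\E\sum_jV((D_j\cap B)\setminus B_j)\le\eps W_0$. A bubble of volume greater than $u$ has at least half of its volume outside $B_j$, so discarding all such bubbles loses expected volume at most $2\eps W_0$.

The remaining random cluster satisfies both upper bounds on volumes. Its expected total volume is at least $(1-3\eps)W_0$, and its expected total perimeter is at most $1+C\eps$ times (\ref{eq:area}). In view of (\ref{eq:scale}), some realization with $W>0$ has the asserted ratio of perimeter to volume.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
By (\ref{eq:trivial}) we may assume that $n\ge n_0$, and we normalize $\sum_iv_i=1$. For each integer $\ell\ge0$, consider the class $\mathcal C_\ell=\{i:e^{-\ell-1}<v_i\le e^{-\ell}\}$. Take the cluster of Proposition \ref{prop:block} with
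\[
u=n^{-3}e^{-\ell}~,~~x=\max(e^{-\ell/n},1/n).
\]
Its total volume is $W_\ell\le n^{-3}\min(1,n^ne^{-\ell})$. As $\theta$ is Lipschitz and bounded below, its ratio $\lambda_\ell$ of perimeter to volume satisfies
\[
\lambda_\ell\le(1+C\eps)\beta_nv_i^{-1/n}\theta(v_i^{1/n})\quad\forall i\in\mathcal C_\ell .
\]

Lay out disjoint copies of this cluster and list their bubbles, copy after copy. For each $i\in\mathcal C_\ell$ in turn, merge consecutive bubbles from the list for as long as their total volume does not exceed $v_i$. The missing volume is at most $u\le en^{-3}v_i$, and we supply it by a separate ball. Discard the unused bubbles; at most one copy is partially used. Placing the different classes far apart, we obtain a cluster with volumes $v$ and total perimeter at most
\[
\sum_\ell\lambda_\ell\sum_{i\in\mathcal C_\ell}v_i+\sum_\ell\lambda_\ell W_\ell+\beta_n\sum_i(en^{-3}v_i)^{\frac{n-1}n}.
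\]
The first term is at most $(1+C\eps)\F_n(v)$, and the third is at most $C\F_n(v)/n$. The second is at most
\[
C\beta_nn^{-3}\sum_{\ell\ge0}e^{\ell/n}\min(1,n^ne^{-\ell})\le C\beta_n/n\le C\F_n(v)/n .\qedhere
\]
\end{proof}

\section{Consequences}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
The second assertion is immediate from Theorem \ref{thm:main}. The third follows from $\theta\ge1/\sqrt2$ and from the second with $k\to\infty$. For the first, let $n\ge n_0$ and $\sum_iv_i=1$, so that $\sum_iv_i^{(n-1)/n}\ge1$. The indices with $v_i^{1/n}\le(1-\eps)/\sqrt2$ contribute at most $\sqrt2(1-\eps)^{n-1}\le C\eps$ to the latter sum. For all other indices, $\theta(v_i^{1/n})\ge1-C\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:components}]
Again let $n\ge n_0$ and $\sum_iv_i=1$. With the open representatives chosen in \cite{MN-connected}, the bubbles have finitely many connected components, and these form a cluster with the same total perimeter \cite[Sections 3 and 4]{MN-connected}. Let $v'$ be its vector of volumes. Then $\I_n(v')\le\I_n(v)$, so $\F_n(v')\le(1+C\eps)\F_n(v)$ by Theorem \ref{thm:main}.

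A bubble of volume $x^n$ contributes $\beta_n\theta(x)/x$ per unit volume to $\F_n$. Since $x\theta'(x)/\theta(x)\le x(1-x)\le1/2$, the function $\theta(x)/\sqrt x$ is non-increasing. So decreasing $x$ increases this contribution, and multiplying $x$ by at most $1-\delta$ increases it by a factor of at least $1+\delta/2$. Hence
\[
\F_n(v')\ge\F_n(v)+\frac{\delta\beta_n}{2\sqrt2}\sum_if_i\,v_i^{\frac{n-1}n},
\]
and the assertion follows.
\end{proof}

We conclude by recording that for equal volumes, the single-scale argument is also informative in low dimension.

\begin{prop}\label{prop:Kelvin}
Let $\chi(p)=\int_0^1\Phi^{-1}(s)\,s^{1/p-1}ds$, and let $B\subset\R^n$ be a ball of unit volume. For every cluster $\Omega$ of $k$ unit volumes in $\R^n$ and every $t>0$,
\[
\frac{A(\Omega)}k\ge\frac1{\sqrt{2t}}\int_{\R^n}\chi(P_t\one_B)\,dx .
\]
\end{prop}

\begin{proof}
We may assume that $\Omega$ is minimizing. We have $\chi(p)=p\,m(1/p)$, where $m(r)=\int_\R(\one_{\{x>0\}}-\Phi(x)^r)\,dx$ is the mean of the distribution function $\Phi^r$. As $m$ is concave and non-negative on $[1,\infty)$, so is $\chi$ on $(0,1]$, and $\chi(0+)=0$.

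The variables $-\log\Phi(g_j)$ are independent standard exponentials. If $I$ minimizes $-\log\Phi(g_j)/p_j$, then $I$ has law $p$, and given $I=j$, the variable $g_j$ has distribution function $\Phi^{1/p_j}$. By (\ref{eq:weak}), $H(p)\ge\sum_{i=1}^k\chi(p_i)$.

By the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, $\int(P_t\one_{\Omega_i}-\lambda)_+\le\int(P_t\one_B-\lambda)_+$ for all $\lambda>0$. Both functions have integral $1$ and $\chi$ is concave, so $\int\chi(P_t\one_{\Omega_i})\ge\int\chi(P_t\one_B)$. Now apply Proposition \ref{prop:monotone}.
\end{proof}

\begin{rem}
Taking large pieces of a periodic foam with bounded cells of unit volume, twice the right-hand side bounds its average cell area from below. Let $n=3$, and let $\sqrt t$ be $s=0.4$ times the radius of $B$. At distance $\rho$ radii from the center, $P_t\one_B$ equals
\[
p(\rho)=\Phi\Big(\frac{1-\rho}s\Big)-\Phi\Big(\frac{-1-\rho}s\Big)-\frac s\rho\Big(\varphi\Big(\frac{1-\rho}s\Big)-\varphi\Big(\frac{1+\rho}s\Big)\Big),
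\]
and the bound is $\beta_3\frac{\sqrt2}s\int_0^\infty\chi(p(\rho))\rho^2d\rho$. Numerical quadrature, which we have not certified, evaluates the integral as $0.297$ and the bound as $5.08$. For comparison, the isoperimetric inequality gives $\beta_3\approx4.836$, and the Weaire--Phelan foam \cite{WP} achieves approximately $5.288$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Almgren}
F.~J. Almgren, Jr.
Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints.
{\em Mem. Amer. Math. Soc.}, 4(165), 1976.

\bibitem{BGL}
D.~Bakry, I.~Gentil, and M.~Ledoux.
{\em Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{BL}
H.~J. Brascamp and E.~H. Lieb.
On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation.
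{\em J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{Hales}
T.~C. Hales. The honeycomb conjecture.
{\em Discrete Comput. Geom.}, 25:1--22, 2001.

\bibitem{HMRR}
M.~Hutchings, F.~Morgan, M.~Ritor\'e, and A.~Ros.
Proof of the double bubble conjecture.
{\em Ann. of Math. (2)}, 155:459--489, 2002.

\bibitem{KSH}
Z.~Kabluchko, M.~Schlather, and L.~de~Haan.
Stationary max-stable fields associated to negative definite functions.
{\em Ann. Probab.}, 37:2042--2065, 2009.

\bibitem{LP}
G.~Last and M.~Penrose.
{\em Lectures on the Poisson process}. Cambridge University Press, 2018.

\bibitem{LL}
E.~H. Lieb and M.~Loss.
{\em Analysis}. American Mathematical Society, second edition, 2001.

\bibitem{Maggi}
F.~Maggi.
{\em Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

\bibitem{MN-Gaussian}
E.~Milman and J.~Neeman.
The Gaussian double-bubble and multi-bubble conjectures.
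{\em Ann. of Math. (2)}, 195:89--206, 2022.

\bibitem{MN-structure}
E.~Milman and J.~Neeman.
The structure of isoperimetric bubbles on $\mathbb R^n$ and $\mathbb S^n$.
{\em Acta Math.}, 234:71--188, 2025.

\bibitem{MN-quintuple}
E.~Milman and J.~Neeman.
Plateau bubbles and the quintuple bubble theorem on $\mathbb S^n$. arXiv:2307.08164.

\bibitem{MN-connected}
E.~Milman and J.~Neeman.
On the connectedness of a minimizing cluster's boundary. arXiv preprint, December 2025.

\bibitem{NS}
M.~Novaga and L.~Song.
Asymptotic isoperimetry for parallelohedra. arXiv:2611.34898, 2026.

\bibitem{PT}
E.~Paolini and V.~M. Tortorelli.
The quadruple planar bubble enclosing equal areas is symmetric.
{\em Calc. Var. Partial Differential Equations}, 59, 2020.

\bibitem{Reichardt}
B.~W. Reichardt.
Proof of the double bubble conjecture in $\mathbb R^n$.
{\em J. Geom. Anal.}, 18:172--191, 2008.

\bibitem{SM}
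J.~M. Sullivan and F.~Morgan.
Open problems in soap bubble geometry.
{\em Internat. J. Math.}, 7:833--842, 1996.

\bibitem{Wang-noncritical}
Z.~Wang. Noncritical multi-bubbles and hyperbolic double bubbles. arXiv:2611.00252, 2026.

\bibitem{Wang}
Z.~Wang. Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue. arXiv:2612.10723, 2026.

\bibitem{WP}
D.~Weaire and R.~Phelan.
A counter-example to Kelvin's conjecture on minimal surfaces.
{\em Phil. Mag. Lett.}, 69:107--110, 1994.

\bibitem{Critical1}
{\em Spherical and Euclidean multi-bubble problem: critical case}. arXiv:2612.11573, 2026.

\bibitem{Critical2}
{\em The critical case of the spherical and Euclidean multi-bubble inequalities}. arXiv:2612.13811, 2026.

\end{thebibliography}

\end{document}
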